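\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{Z}_{>0}}
\newcommand{\Nz}{\mathbb{Z}_{\geq 0}}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ld}{\lambda}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}

\title[Contractible Cuntz algebras]{Contractible Cuntz algebras
  on quotients of $L^p$~spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are infinite dimensional contractible Banach algebras.
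For $1<p<2$, the Leavitt algebra $L_\infty$ has a completion which is
purely infinite, simple, and contractible, and which as a Banach space is
isomorphic to a quotient of~$\ell^p$. In particular, an infinite
dimensional amenable Banach algebra can be superreflexive. There is no
such contractible algebra for $p\geq 2$.

We also prove that every separable Banach algebra embeds isometrically in
a separable purely infinite simple Banach algebra which has a diagonal of
norm one.
\end{abstract}

\maketitle

The $L^p$~Cuntz algebras $\mathcal{O}_d^p$ of~\cite{Ph1} are completions
of the Leavitt algebras~$L_d$. Phillips showed in~\cite{Ph2} that, like the
C*-algebras $\mathcal{O}_d$ of~\cite{Cu}, they are purely infinite, simple,
and amenable. We show here that if $L^p$~spaces are replaced by their
quotients, then a completion of $L_\infty$ can keep the first two
properties and have a far stronger form of the third: it can be
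contractible. This settles two old problems about Banach algebras.

A Banach algebra is amenable if its continuous derivations into dual Banach
bimodules are inner, and contractible if the same holds for all Banach
bimodules. Finite direct sums of full matrix algebras are contractible.
The first problem, which dates from the 1970s, is whether anything else is.
(See~\cite{He}, and Section~4.1 of~\cite{Ru2}.) Contractibility is known
to force finite dimensionality under approximation hypotheses on the
algebra or its modules (\cite{Ta},~\cite{Se}), and for closed algebras of
operators on Hilbert space~\cite{PS}. Ozawa~\cite{Oz} extended the latter
result to spaces with the uniform approximation property, which include
all $L^p$~spaces. The second problem, which comes from~\cite{GRW}, is
whether an amenable Banach algebra which is reflexive as a Banach space
must be finite dimensional. Partial results are in~\cite{Ru1}. We know of
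no earlier counterexample for either problem.

We prove the following.
\begin{itemize}
\item
For $p\in(1,2)$, the algebra $L_\infty$ has a purely infinite simple
contractible completion which is isomorphic, as a Banach space, to a
quotient of~$\ell^p$. (See Theorem~\ref{T:Lp}.) This one algebra answers
both problems.
\item
Every separable Banach algebra embeds isometrically in a separable purely
infinite simple contractible Banach algebra. (See Theorem~\ref{T:Emb}.)
\item
The exponent $2$ is the exact boundary. There is an infinite dimensional
contractible Banach algebra isomorphic to a quotient of $\ell^p$ if and
only if $p<2$. There is one acting on a subspace or quotient of $\ell^p$
if and only if $p\neq 2$. (See Theorem~\ref{T:Sharp}.)
\end{itemize}

Any such algebra must fail the approximation property, and we start from
the proof that this property can fail. Let $s_j,t_j$ be the generators
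of~$L_\infty$, and let $\Delta_k$ be the average of $t_j\otimes s_j$ over
the $k$th dyadic block of indices. Multiplication sends $\Delta_k$ to~$1$.
The method of Enflo~\cite{En}, in the form given by Davie~\cite{Dv}, writes
$\Delta_k-\Delta_{k+1}$ as an average of elementary tensors, and produces
norms on the spans of the generators in which their factors are small.
We apply the same decomposition to $g\Delta_k-\Delta_{k+1}g$ for every
generator~$g$. The new point is that all the resulting factors can be made
small at once in a nonzero \emph{submultiplicative} norm. This is possible
because the only large terms in their products cancel;
see~(\ref{Eq:Cancel}). The tensors $\Delta_k$ then converge to a diagonal.
To embed a given algebra, we combine this with a Banach algebra version of
the Fock space constructions of Pimsner~\cite{Pi} and Kumjian~\cite{Ku}.

Section~\ref{Sec:Plm} describes the algebras to be completed and shows that
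suitable completions are purely infinite. Section~\ref{Sec:Crit} gives a
criterion for contractibility and the estimate needed to verify it.
Section~\ref{Sec:Emb} proves the embedding theorem; a reader who wants
just one example may stop there. Section~\ref{Sec:Lp} constructs the
examples on quotients of~$\ell^p$. Section~\ref{Sec:Sharp} shows that the
exponents cannot be improved, and ends with some questions.

All scalars are complex. Isomorphisms need not be isometric.

\begin{ntn}\label{N:Basic}
We write $L(E)$ for the algebra of bounded operators on a Banach
space~$E$, and $\pt$ for the projective tensor product. The conjugate
exponent of $p$ is~$p'$. For finitely supported $u,v\colon\N\to\C$, set
$\langle u,v\rangle=\sum_j u(j)\overline{v(j)}$. If $C$ is a scalar matrix
with countable index sets, then $\|C\|_{(p)}$ is the norm of the bilinear
form $(f,f')\mapsto\sum_{\ld,\mu}C(\ld,\mu)f(\ld)f'(\mu)$ on
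$\ell^p\times\ell^p$. Equivalently, it is the norm of $C$ as an operator
from $\ell^p$ to~$\ell^{p'}$. Absolutely convex hulls are algebraic, that
is, no closure is taken.
\end{ntn}

\section{Preliminaries}\label{Sec:Plm}

We recall the definitions of diagonals and of pure infiniteness, and record
two facts about matrices. We then introduce the algebras to be completed.

\begin{dfn}\label{D:Diag}
Let $A$ be a unital Banach algebra. Make $A\pt A$ a bimodule by
$a(x\otimes y)=ax\otimes y$ and $(x\otimes y)a=x\otimes ya$. A
\emph{diagonal} for $A$ is an element $\Delta\in A\pt A$ such that
$a\Delta=\Delta a$ for all $a\in A$, and such that the multiplication map
$A\pt A\to A$ sends $\Delta$ to~$1$.
\end{dfn}

A Banach algebra is contractible if and only if it is unital and has a
diagonal. (See~\cite{CL}, or Section~4.1 of~\cite{Ru2}.) Contractible
Banach algebras are clearly amenable.

As in~\cite{Ph2}, a unital Banach algebra $A\not\cong\C$ is \emph{purely
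infinite} if for each nonzero $a\in A$ the equation $xay=1$ has a solution
with $x,y\in A$. Such an algebra is simple.

\begin{lem}\label{L:Mat}
Let $p\in[1,2)$, and set $\sigma=2/p-1$.
\begin{enumerate}
\item\label{L:Mat-1}
If the entries of $C$ have modulus at most $\alpha$ and
$\|C\|_{(2)}\leq\beta$, then
$\|C\|_{(p)}\leq\alpha^{\sigma}\beta^{1-\sigma}$.
\item\label{L:Mat-2}
For all matrices $M$ and $C$, we have
$\|M\otimes C\|_{(p)}\leq\|M\|_{(p)}\|C\|_{(p)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~(\ref{L:Mat-1}) is the Riesz--Thorin Theorem, since
$\|C\|_{(1)}\leq\alpha$. Part~(\ref{L:Mat-2}) is standard (see~\cite{Be}),
and is trivial for $p=1$. For $p>1$, let $f$ be a finitely supported
function of two variables, and set $h(\ld,\cdot)=Cf(\ld,\cdot)$. Since
$p\leq p'$, Minkowski's inequality gives
\begin{align*}
\|(M\otimes C)f\|_{p'}
&\leq\|M\|_{(p)}\Big(\sum_{\mu}\|h(\cdot,\mu)\|_p^{p'}\Big)^{1/p'}\\
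&\leq\|M\|_{(p)}\Big(\sum_{\ld}\|h(\ld,\cdot)\|_{p'}^{p}\Big)^{1/p}
\leq\|M\|_{(p)}\|C\|_{(p)}\|f\|_p.\qedhere
\end{align*}
\end{proof}

The \emph{Leavitt algebra} $L_\infty$ is the universal unital algebra with
generators $s_j$ and $t_j$, for $j\in\N$, and relations
$t_is_j=\delta_{i,j}\cdot 1$. It is simple; see Section~4 of~\cite{AGP}.
We need a version with coefficients.

\begin{dfn}\label{D:R}
Let $B$ be a unital algebra, and let $\ph\colon B\to\C$ be linear with
$\ph(1)=1$. Let $V$ be a vector space with basis $(e_j)_{j\in\N}$. Set
\[
F_0=B,\qquad F_{m+1}=B\otimes V\otimes F_m,\qquad
F=\bigoplus_{m=0}^{\infty}F_m,
\]
with algebraic tensor products and direct sum. Identify $B$ with an algebra
of linear maps on $F$ by letting it act by left multiplication on the first
tensor factor. Define linear maps $s_j$ and $t_j$ on $F$ by
\[
s_j\xi=1\otimes e_j\otimes\xi,\qquad
t_j(b\otimes e_i\otimes\xi)=\delta_{i,j}\ph(b)\xi,\qquad t_jF_0=\{0\}.
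\]
Let $R=R(B,\ph)$ be the algebra generated by $B$ and all $s_j$ and~$t_j$.
Let $\xi_0$ be the vector $1\in F_0$, and let $P\colon F\to F_0=B$ be the
coordinate projection. Define $\Phi\colon R\to\C$ by
$\Phi(r)=\ph(P(r\xi_0))$.
\end{dfn}

\begin{lem}\label{L:R}
Let $b\in B$, let $r\in R$, and let $i,j\in\N$.
\begin{enumerate}
\item\label{L:R-1}
$t_ibs_j=\delta_{i,j}\ph(b)\cdot 1$.
\item\label{L:R-2}
$\Phi(b)=\ph(b)$ and $\Phi(bs_ir)=\Phi(rt_ib)=0$.
\item\label{L:R-3}
$t_nrs_n=\Phi(r)\cdot 1$ for all sufficiently large~$n$.
\item\label{L:R-4}
If $B=\C$, then $R=L_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (\ref{L:R-1}) and~(\ref{L:R-2}) follow from the definitions.
By~(\ref{L:R-1}), $R$ is spanned by words in which no $t_i$ occurs to the
left of an~$s_j$. Such a word is in $B$, or has one of the forms $bs_ir'$
and $r't_ib$. In each case (\ref{L:R-3}) follows from (\ref{L:R-1})
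and~(\ref{L:R-2}). If $B=\C$, then $R$ is a nonzero quotient of the simple
algebra~$L_\infty$, which gives~(\ref{L:R-4}).
\end{proof}

\begin{dfn}\label{D:Reg}
A seminorm on $R$ is \emph{regular} if it is submultiplicative,
$|\Phi(r)|\leq\|r\|$ for all $r\in R$, and
$\sup_j\|s_j\|\cdot\|t_j\|<\infty$. Given such a seminorm, let $A_0$ be the
Hausdorff completion of~$R$, extend $\Phi$ to $A_0$ by continuity, and set
\[
J=\{a\in A_0\colon\Phi(xay)=0\text{ for all }x,y\in A_0\}.
\]
This is a closed ideal. We call $A=A_0/J$ the \emph{reduced completion}
of~$R$. Since $\Phi$ vanishes on~$J$, it induces a functional of norm at
most $1$ on~$A$.
\end{dfn}

\begin{prp}\label{P:PI}
The reduced completion of $R$ in a regular seminorm is infinite
dimensional, purely infinite, and simple.
\end{prp}

\begin{proof}
Since $\Phi(1)=1$, we have $A\neq\{0\}$. The relations
$t_is_j=\delta_{i,j}\cdot 1$ then show that the images of the $s_j$ are
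linearly independent.

The maps $a\mapsto t_nas_n$ on $A_0$ are uniformly bounded. So
Lemma~\ref{L:R}(\ref{L:R-3}) and density give $t_nas_n\to\Phi(a)\cdot 1$
for all $a\in A_0$. If $a\notin J$, choose $x,y\in A_0$ with $\Phi(xay)=1$.
For large~$n$, the element $c=t_nxays_n$ is invertible, and
$(c^{-1}t_nx)a(ys_n)=1$.
\end{proof}

\section{A criterion for contractibility}\label{Sec:Crit}

In this section we list elements of $R$ whose smallness forces a completion
to be contractible. We then estimate their products.

For $k\in\N$, set
\[
I_k=\{j\in\N\colon 2^k\leq j<2^{k+1}\},\qquad
\Omega_k=\Z/(3\cdot 2^k)\Z,\qquad \gamma_k=\sqrt{k}\,2^{-k/2}.
\]
The sequence $(\gamma_k)$ is nonincreasing. We write $\mathbb{E}_\om$ for
the average over $\om\in\Omega_k$. An \emph{index pair} is a pair
$\nu=(k,l)$ of integers with $k\geq 1$ and $0\leq l\leq k$.

The next lemma is Davie's construction~\cite{Dv}, repeated independently
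for every index pair, with random signs added to separate different pairs.

\begin{lem}\label{L:Davie}
There are $K\geq 1$ and, for each index pair $\nu=(k,l)$ and each
$\om\in\Omega_k$, functions $u_{\nu,\om}$ supported in $I_k$ and
$v_{\nu,\om}$ supported in $I_{k+1}$, with the following properties.
\begin{enumerate}
\item\label{L:Davie-1}
All values of $u_{\nu,\om}$ and $v_{\nu,\om}$ have modulus at
most~$2^{-k/2}$.
\item\label{L:Davie-2}
For $i,i'\in I_k$ and $j,j'\in I_{k+1}$,
\begin{gather*}
\mathbb{E}_\om u_{\nu,\om}(i)\overline{u_{\nu,\om}(i')}
 =2^{-k}\delta_{i,i'},\qquad
\mathbb{E}_\om v_{\nu,\om}(j)\overline{v_{\nu,\om}(j')}
 =2^{-k-1}\delta_{j,j'},\\
\mathbb{E}_\om u_{\nu,\om}(i)\overline{v_{\nu,\om}(j)}=0.
\end{gather*}
\item\label{L:Davie-3}
$|\langle u_{\nu,\om},u_{\nu,\om'}\rangle
 -\langle v_{\nu,\om},v_{\nu,\om'}\rangle|\leq K\gamma_k$
for all $\om,\om'\in\Omega_k$.
\item\label{L:Davie-4}
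If $\nu\neq\nu'$, if $w\in\{u_{\nu,\om},v_{\nu,\om}\}$ and
$w'\in\{u_{\nu',\om'},v_{\nu',\om'}\}$, and if $w$ and $w'$ are both
supported in~$I_m$, then $|\langle w,w'\rangle|\leq K\gamma_m$.
\end{enumerate}
\end{lem}

\begin{proof}
The sets $\{i,2i,2i+1\}$, for $i\in I_k$, partition $I_k\cup I_{k+1}$.
Partition the characters of $\Omega_k$ into triples, also indexed by~$I_k$.
For each $\nu=(k,l)$ and $i\in I_k$, choose a uniformly random bijection
from $\{i,2i,2i+1\}$ to the $i$th triple. This gives an enumeration
$(\chi_{\nu,j})_{j\in I_k\cup I_{k+1}}$ of the characters of~$\Omega_k$.
Also choose uniformly random signs $\zeta_{\nu,j}\in\{-1,1\}$. All choices
are independent. Set
\[
u_{\nu,\om}(i)=2^{-k/2}\zeta_{\nu,i}\chi_{\nu,i}(\om),\qquad
v_{\nu,\om}(j)=2^{-(k+1)/2}\zeta_{\nu,j}\chi_{\nu,j}(\om)
\]
for $i\in I_k$ and $j\in I_{k+1}$. Then (\ref{L:Davie-1}) is clear, and
(\ref{L:Davie-2}) is orthogonality of characters.

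Let $Z_1,\ldots,Z_n$ be independent complex random variables with mean zero
and $|Z_i|\leq 2$. Hoeffding's inequality~\cite{Ho}, applied to the real
and imaginary parts, shows that $|\sum_iZ_i|>\tau\sqrt n$ has probability
at most $4e^{-\tau^2/16}$. The difference in~(\ref{L:Davie-3}) is
\[
2^{-k}\sum_{i\in I_k}
\big(\chi_{\nu,i}-\tfrac12\chi_{\nu,2i}-\tfrac12\chi_{\nu,2i+1}\big)
(\om-\om'),
\]
and the summands satisfy these hypotheses. The scalar product
in~(\ref{L:Davie-4}) is
$2^{-m}\sum_{j\in I_m}\zeta_{\nu,j}\zeta_{\nu',j}\theta_j$, in which the
$\theta_j$ have modulus $1$ and depend only on the characters. After
conditioning on the characters, these summands satisfy the hypotheses too.

Thus each inequality whose right hand side is $K\gamma_m$ fails with
probability at most $4e^{-K^2m/16}$. For a given~$m$, there are at most
$9(m+1)4^m$ such inequalities in~(\ref{L:Davie-3}) and at most
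$36(m+1)^24^m$ in~(\ref{L:Davie-4}). For large~$K$, the sum of all the
failure probabilities is less than~$1$.
\end{proof}

We fix these functions for the rest of the paper.

\begin{ntn}\label{N:XY}
Let $R=R(B,\ph)$, and let $g_0,g_1,g_2,\ldots$ be a sequence in $R$ with
$g_0=1$. For finitely supported $u\colon\N\to\C$, set
\[
t(u)=\sum_ju(j)t_j\qquad\text{and}\qquad s(u)=\sum_j\overline{u(j)}s_j,
\]
so that $t(u)s(v)=\langle u,v\rangle\cdot 1$. For $\nu=(k,l)$ and
$\om\in\Omega_k$, set
\[
X_{\nu,\om}=g_lt(u_{\nu,\om})+t(v_{\nu,\om})\qquad\text{and}\qquad
Y_{\nu,\om}=s(u_{\nu,\om})-s(v_{\nu,\om})g_l.
\]
\end{ntn}

\begin{prp}\label{P:Crit}
Let $\|\cdot\|$ be a regular seminorm on $R$ for which the elements $g_l$
generate a dense subalgebra. Suppose that there are $k_0\in\N$ and a
summable sequence $(\eta_k)$ such that
\[
\|X_{\nu,\om}\|\cdot\|Y_{\nu,\om}\|\leq\eta_k
\]
whenever $\nu=(k,l)$ with $k\geq k_0$ and $\om\in\Omega_k$. Then the
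reduced completion $A$ has a diagonal of norm at most
$\sup_j\|s_j\|\cdot\|t_j\|$.
\end{prp}

\begin{proof}
Define
\[
\Delta_k=2^{-k}\sum_{j\in I_k}t_j\otimes s_j\in A\pt A.
\]
Multiplication sends $\Delta_k$ to~$1$, and
$\|\Delta_k\|\leq\sup_j\|s_j\|\cdot\|t_j\|$. Let $\nu=(k,l)$. By
Lemma~\ref{L:Davie}(\ref{L:Davie-2}), the average of
$t(u_{\nu,\om})\otimes s(u_{\nu,\om})$ is $\Delta_k$, the average of
$t(v_{\nu,\om})\otimes s(v_{\nu,\om})$ is $\Delta_{k+1}$, and the averages
of the two mixed tensors are zero. Therefore
\[
\mathbb{E}_\om\,X_{\nu,\om}\otimes Y_{\nu,\om}
 =g_l\Delta_k-\Delta_{k+1}g_l.
\]
So $\|g_l\Delta_k-\Delta_{k+1}g_l\|\leq\eta_k$ for $k\geq\max(k_0,l)$.

Taking $l=0$, we see that $(\Delta_k)$ converges in norm, say to~$\Delta$.
Fixing $l$ and letting $k\to\infty$ gives $g_l\Delta=\Delta g_l$. The set
of $a\in A$ with $a\Delta=\Delta a$ is a closed subalgebra, so it is all
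of~$A$.
\end{proof}

It remains to find such a seminorm. The main obstacle would be a large
product $X_{\nu,\om}Y_{\nu',\om'}$. The next lemma shows that there is
none, even after the factors are enlarged exponentially.

\begin{lem}\label{L:Prod}
Let $p\in[1,2)$, and set $\sigma=2/p-1$ and $\ep=\sigma/8$. There is
$k_0\in\N$ for which the following holds. Let $\Lambda$ be the disjoint
union of $\N$ and the set of all $(\nu,\om)$ with $\nu=(k,l)$, $k\geq k_0$,
and $\om\in\Omega_k$. Define $x_\ld,y_\ld\in R$, for $\ld\in\Lambda$, by
\[
x_j=t_j,\qquad y_j=s_j,\qquad
x_{(\nu,\om)}=2^{\ep k}X_{\nu,\om},\qquad
y_{(\nu,\om)}=2^{\ep k}Y_{\nu,\om}.
\]
Set $D(\ld,\mu)=1$ if $\ld=\mu\in\N$, and $D(\ld,\mu)=0$ otherwise. Then
there are matrices $C_{l,l'}$ on $\Lambda\times\Lambda$, for $l,l'\in\Nz$,
such that:
\begin{enumerate}
\item\label{L:Prod-1}
For all $\ld,\mu\in\Lambda$, with only finitely many nonzero coefficients,
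\[
x_\ld y_\mu=D(\ld,\mu)\cdot 1+\sum_{l,l'}C_{l,l'}(\ld,\mu)g_lg_{l'}.
\]
\item\label{L:Prod-2}
Every $C_{l,l'}$ vanishes on $\N\times\N$.
\item\label{L:Prod-3}
$\sum_{l,l'}\|C_{l,l'}\|_{(p)}\leq\frac12$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu=(k,l)$ and $\nu'=(k',l')$. Abbreviate $u_{\nu,\om}$,
$v_{\nu,\om}$, $u_{\nu',\om'}$, and $v_{\nu',\om'}$ to $u$, $v$, $u'$,
and~$v'$. For $\nu\neq\nu'$ we use
\begin{equation}\label{Eq:Diff}
X_{\nu,\om}Y_{\nu',\om'}
 =\langle u,u'\rangle g_l-\langle u,v'\rangle g_lg_{l'}
  +\langle v,u'\rangle g_0-\langle v,v'\rangle g_{l'},
\end{equation}
which is zero unless $|k-k'|\leq 1$. For $\nu=\nu'$, the two middle terms
vanish and the other two combine:
\begin{equation}\label{Eq:Cancel}
X_{\nu,\om}Y_{\nu,\om'}
 =\big(\langle u,u'\rangle-\langle v,v'\rangle\big)g_l.
\end{equation}
Finally, for $j\in\N$,
\begin{equation}\label{Eq:Gen}
X_{\nu,\om}s_j=u(j)g_l+v(j)g_0\qquad\text{and}\qquad
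t_jY_{\nu,\om}=\overline{u(j)}g_0-\overline{v(j)}g_l.
\end{equation}

With the index pairs fixed, each scalar coefficient in these formulas is a
matrix in the remaining variables $(\om,\om')$, $(\om,j)$, or $(j,\om)$.
Call it a \emph{block of level~$k$}. There are at most $16(k+1)^2$ nonzero
blocks of level~$k$. By Lemma~\ref{L:Davie}, their entries have modulus at
most~$K\gamma_k$. By Lemma~\ref{L:Davie}(\ref{L:Davie-2}), the matrices
$U=(u_{\nu,\om}(j))_{j,\om}$ and $W=(v_{\nu,\om}(j))_{j,\om}$ satisfy
$\|UU^*\|=3$ and $\|WW^*\|=\frac32$ on~$\ell^2$. Hence every block has
operator norm at most $5$ on~$\ell^2$.

Passing from $X,Y$ to $x,y$ multiplies a block of level $k$ by at most
$2^{\ep(2k+1)}\leq 2\cdot 2^{\sigma k/4}$. By
Lemma~\ref{L:Mat}(\ref{L:Mat-1}), the norm $\|\cdot\|_{(p)}$ of the
rescaled block is at most
\[
2\cdot 2^{\sigma k/4}\,5^{1-\sigma}(K\gamma_k)^{\sigma}
 \leq 10K\sqrt k\,2^{-\sigma k/4}.
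\]
Choose $k_0$ so that
$\sum_{k\geq k_0}160K(k+1)^2\sqrt k\,2^{-\sigma k/4}\leq\frac12$. Write
each lone factor $g_l$ as $g_lg_0$. Let $C_{l,l'}$ be the sum of the
rescaled blocks which occur as coefficients of the formal product
$g_lg_{l'}$, each extended by zero to $\Lambda\times\Lambda$. All three
conclusions follow.
\end{proof}

\section{Embedding in contractible algebras}\label{Sec:Emb}

We now construct a seminorm satisfying the criterion. It will be the
operator seminorm defined by an absolutely convex subset of~$F$.

\begin{thm}\label{T:Emb}
Let $B_0$ be a separable unital Banach algebra with $\|1\|=1$. Then there
are a separable infinite dimensional Banach algebra $A$ and a unital
isometric homomorphism $B_0\to A$ such that $A$ is purely infinite and
simple and has a diagonal of norm~$1$. In particular, $A$ is contractible.
\end{thm}

An arbitrary separable Banach algebra can be treated by first adjoining an
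identity. Already the case $B_0=\C$ solves the first problem of the
introduction.

\begin{proof}[Proof of Theorem~\ref{T:Emb}]
We first enlarge $B_0$ so that one functional detects its norm. Identify
$B_0$ with the left multiplication operators in $L(B_0)$. Choose
functionals $f_0,f_1,\ldots$ of norm $1$ on $B_0$ with $f_0(1)=1$ and
$\sup_n|f_n(b)|=\|b\|$ for all $b\in B_0$. Define $q_n\in L(B_0)$ by
$q_n(c)=f_n(c)\cdot 1$. Let $B\subset L(B_0)$ be the closed subalgebra
generated by $B_0$ and the~$q_n$, and set $\ph(b)=f_0(b(1))$ for $b\in B$.
Then $B$ is separable, $\|\ph\|=\ph(1)=1$, $\|q_n\|=1$, and
\begin{equation}\label{Eq:Norming}
\|b\|=\sup_n|\ph(q_nb)|\qquad\text{for }b\in B_0.
\end{equation}

Let $R=R(B,\ph)$, and let $S$ be the closed unit ball of~$B$. Let
$g_0=1,g_1,g_2,\ldots$ list all $s_j$, all $t_j$, and a countable dense
subset of~$S$. Take $\Lambda$, $x_\ld$, and $y_\ld$ from
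Lemma~\ref{L:Prod} with $p=1$, so that $\ep=\frac18$. Each $x_\ld$ is in
$\sum_jRt_j$, and each $y_\mu$ is in $\sum_js_jR$. Hence
Lemma~\ref{L:R}(\ref{L:R-1}) gives
\begin{equation}\label{Eq:xby}
x_\ld by_\mu=\ph(b)x_\ld y_\mu\qquad\text{for }b\in B.
\end{equation}

For $m\in\Nz$, let $H_m\subset F$ be the absolutely convex hull of the
vectors
\begin{equation}\label{Eq:Vec}
b_0y_{\mu_1}b_1y_{\mu_2}\cdots y_{\mu_n}b_n\xi_0,
\end{equation}
with $0\leq n\leq m$, $b_0,\ldots,b_n\in S$, and
$\mu_1,\ldots,\mu_n\in\Lambda$. Set $H=\bigcup_mH_m$. Clearly
$bH_m\subset H_m$ for $b\in S$, and $y_\mu H_m\subset H_{m+1}$. In
particular, $s_jH_m\subset H_{m+1}$. If $n\geq 1$, the vector
in~(\ref{Eq:Vec}) has no component in~$F_0$. So $P(H)\subset S$.

We claim that $t_jH_m\subset H_m$ for all $j$ and~$m$. We use induction
on~$m$. The case $m=0$ holds because $t_jF_0=\{0\}$. Let $m\geq 1$, and
consider a vector $\xi=b_0y_\mu\xi'$ with $b_0\in S$ and
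$\xi'\in H_{m-1}$. By~(\ref{Eq:xby}),
\[
t_j\xi=\ph(b_0)(t_jy_\mu)\xi'.
\]
If $\mu\in\N$, then $t_jy_\mu$ is $0$ or~$1$. Otherwise, at most one term
of the formula for $t_jY_{\nu,\om}$ in~(\ref{Eq:Gen}) is nonzero. So
$t_jy_\mu=cg_l$ for some $l$, with $|c|\leq 2^{\ep k}2^{-k/2}\leq 1$. If
$g_l\in S$, then $g_l\xi'\in H_{m-1}$. If $g_l=s_i$, then
$g_l\xi'\in H_m$. If $g_l=t_i$, then $g_l\xi'\in H_{m-1}$ by the induction
hypothesis. In all cases $t_j\xi\in H_m$, which proves the claim.

It follows that $g_lH\subset H$ for all~$l$. Next we show that
$x_\ld H\subset H$ for all $\ld\in\Lambda$. We have $x_\ld F_0=\{0\}$. For
$b_0\in S$ and $\xi'\in H$, we have
\[
x_\ld b_0y_\mu\xi'=\ph(b_0)(x_\ld y_\mu)\xi'.
\]
By Lemma~\ref{L:Prod}, the element $x_\ld y_\mu$ is in the absolutely
convex hull of the products $g_lg_{l'}$. So this vector is in~$H$.

For $r\in R$, define
\[
\|r\|=\inf\{c>0\colon rH\subset cH\}.
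\]
This quantity is subadditive, absolutely homogeneous, and
submultiplicative. It is at most $1$ on $S$ and on all $x_\ld$ and~$y_\ld$.
These elements generate~$R$, so it is finite everywhere. Since $\xi_0\in H$
and $P(H)\subset S$, we have $|\Phi(r)|\leq\|r\|$. Thus we have a regular
seminorm, with $\|s_j\|,\|t_j\|\leq 1$. It is dominated on $B$ by the
original norm, so the $g_l$ generate a dense subalgebra. Moreover,
\[
\|X_{\nu,\om}\|\cdot\|Y_{\nu,\om}\|\leq 2^{-2\ep k}
\]
for $\nu=(k,l)$ with $k\geq k_0$.

Let $A$ be the reduced completion. It is separable. By
Proposition~\ref{P:PI}, it is infinite dimensional, purely infinite, and
simple. By Proposition~\ref{P:Crit}, it has a diagonal of norm at most~$1$,
hence exactly~$1$. The map $B\to A$ is unital and contractive. For
$b\in B_0$ and $n\in\Nz$,
\[
|\ph(q_nb)|=|\Phi(q_nb)|\leq\|q_n\|_A\|b\|_A\leq\|b\|_A.
\]
By~(\ref{Eq:Norming}), the map is isometric on~$B_0$.
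\end{proof}

\section{Contractible algebras on quotients of $\ell^p$}\label{Sec:Lp}

The goal of this section is to control the Banach space underlying the
algebra. We put an $\ell^p$~norm on the coefficients of words in which all
the $y_\ld$ precede all the~$x_\ld$. The work is in returning a product of
two such expressions to this form.

Throughout the section, fix $p\in(1,2)$ and take $B=\C$, so that
$R=L_\infty$. Let $g_0=1$, and let $g_1,g_2,\ldots$ list all $s_j$
and~$t_j$. Take $\ep$, $\Lambda$, $x_\ld$, $y_\ld$, $D$, and $C_{l,l'}$
from Lemma~\ref{L:Prod}. Since $p\leq 2$, we have $\|D\|_{(p)}=1$.

\begin{ntn}\label{N:Pat}
A \emph{pattern} is a finite word $\pi$ in two symbols $\sx$ and~$\sy$. Its
length is~$|\pi|$. Its \emph{type} is $(m,n)\in\Nz^2$ if it has $m$ symbols
$\sy$ and $n$ symbols~$\sx$. For finitely supported
$c\colon\Lambda^{|\pi|}\to\C$, define
\[
T_\pi(c)=2^{-|\pi|}\sum_{\ld_1,\ldots,\ld_{|\pi|}\in\Lambda}
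 c(\ld_1,\ldots,\ld_{|\pi|})\,r_1r_2\cdots r_{|\pi|}\in L_\infty,
\]
where $r_i$ is $x_{\ld_i}$ or $y_{\ld_i}$ according as the $i$th symbol of
$\pi$ is $\sx$ or~$\sy$. The pattern $\sy^m\sx^n$ is called \emph{normal}.
For $a=(m,n)$, we abbreviate $T_{\sy^m\sx^n}$ to~$T_a$. In particular,
$T_{(0,0)}(c)=c\cdot 1$ for $c\in\C$.

For $h=(h_1,h_2)\in\Z^2$, set
\[
\theta(h)=4\left(\tfrac34\right)^{\max(|h_1|,|h_2|)}
\qquad\text{and}\qquad w(h)=(1+|h_1|+|h_2|)^2.
\]
\end{ntn}

\begin{lem}\label{L:Rewrite}
Let $a,a'\in\Nz^2$, and let $z$ and $z'$ be finitely supported functions in
the domains of $T_a$ and~$T_{a'}$. Then we can write
\[
T_a(z)T_{a'}(z')=\sum_hT_{a+a'+h}(z_h),
\]
a finite sum over $h\in\Z^2$ with $a+a'+h\in\Nz^2$, in such a way that
$\|z_h\|_p\leq\theta(h)\|z\|_p\|z'\|_p$.
\end{lem}

Summing two variables of a function against a matrix is not a bounded
operation for the $\ell^p$~norm in general. We therefore keep track of a
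factorization of the coefficients.

\begin{proof}[Proof of Lemma~\ref{L:Rewrite}]
We may assume $\|z\|_p=\|z'\|_p=1$. Call a pair $(\pi,c)$ \emph{admissible}
if the positions of $\pi$ can be divided into \emph{left} and \emph{right}
positions so that the following two conditions hold.
\begin{enumerate}
\item\label{Adm-1}
Whenever an $\sx$ occurs anywhere before a $\sy$, that $\sx$ is in a left
position and that $\sy$ is in a right position.
\item\label{Adm-2}
Write $\ld^L$ and $\ld^R$ for the tuples of variables in left and right
positions. There are finitely supported functions $f$ and~$f'$, and a
matrix $M$ with countable index sets, such that
$\|f\|_p,\|f'\|_p,\|M\|_{(p)}\leq 1$ and
\[
c(\ld^L,\ld^R)
 =\sum_{\alpha,\beta}M(\alpha,\beta)f(\ld^L,\alpha)f'(\beta,\ld^R).
\]
\end{enumerate}
Condition~(\ref{Adm-2}) gives
$|c(\ld^L,\ld^R)|\leq\|f(\ld^L,\cdot)\|_p\|f'(\cdot,\ld^R)\|_p$. Hence
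$\|c\|_p\leq 1$.

The product $T_a(z)T_{a'}(z')$ equals $T_\pi(z\otimes z')$, where $\pi$ is
the concatenation of the two normal patterns. This pair is admissible:
declare the positions of the first factor left and those of the second
right, and let $M$ be the $1\times1$ matrix~$1$.

Suppose that $(\pi,c)$ is admissible and $\pi$ is not normal. Then $\pi$
has adjacent symbols $\sx\sy$, in positions $i$ and $i+1$. The first is a
left position and the second is a right position. Substitute
Lemma~\ref{L:Prod}(\ref{L:Prod-1}) for $x_{\ld_i}y_{\ld_{i+1}}$ in
$T_\pi(c)$. We get one term for each nonzero matrix $C$ in the list
$D,(C_{l,l'})_{l,l'}$. We describe it by a new pair $(\pi_C,c_C)$.

To get $\pi_C$, delete positions $i$ and $i+1$. If $C=C_{l,l'}$, insert in
their place one position for each of $g_l$ and $g_{l'}$ which is not~$1$.
A factor $t_j=x_j$ gives a left position with symbol~$\sx$, and a factor
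$s_j=y_j$ gives a right position with symbol~$\sy$.
Condition~(\ref{Adm-1}) persists. Indeed, any old $\sy$ after an inserted
position came after the deleted~$\sx$, and any old $\sx$ before an inserted
position came before the deleted~$\sy$.

To get $c_C$, regard $\ld_i$ as part of the variable $\alpha$, and
$\ld_{i+1}$ as part of~$\beta$. Replace $M$ by $M\otimes C/\|C\|_{(p)}$,
which has norm at most $1$ by Lemma~\ref{L:Mat}(\ref{L:Mat-2}). For each
inserted position, tensor $f$ (if the position is left) or $f'$ (if it is
right) with the point mass at the corresponding $j\in\N$. Then
$(\pi_C,c_C)$ is admissible, and
\begin{equation}\label{Eq:Step}
T_\pi(c)=\sum_C2^{|\pi_C|-|\pi|}\|C\|_{(p)}\,T_{\pi_C}(c_C).
\end{equation}
Discard the terms with $c_C=0$. Only finitely many remain, because $c$ is
finitely supported. We have $|\pi_D|=|\pi|-2$ and $|\pi_C|\leq|\pi|$ for
all~$C$. So the coefficients in~(\ref{Eq:Step}) have sum at most
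$\frac14+\frac12=\frac34$. Each coordinate of the type changes by at
most~$1$.

Apply~(\ref{Eq:Step}) repeatedly to all terms whose patterns are not
normal. We check that this process stops. Call a position \emph{original}
if it was not inserted at any step. At an inserted position, the variable
is restricted to~$\N$. So if both deleted positions are inserted ones,
Lemma~\ref{L:Prod}(\ref{L:Prod-2}) shows that only the term with $C=D$
survives, and the length decreases. Otherwise, the number of original
positions decreases and the length does not increase. Thus the length plus
the number of original positions decreases at every step.

We end with a finite combination of terms $T_\pi(c)$ with $\pi$ normal and
$\|c\|_p\leq 1$. The terms reached after exactly $n$ steps have
coefficients with sum at most $(\frac34)^n$. A term of type $a+a'+h$
requires at least $\max(|h_1|,|h_2|)$ steps. Collecting terms by type and
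summing the geometric series proves the lemma.
\end{proof}

\begin{thm}\label{T:Lp}
Let $p\in(1,2)$. Then $L_\infty$ has an algebra norm whose completion $A_p$
is purely infinite, simple, and contractible, and is isomorphic as a Banach
space to a quotient of~$\ell^p$.
\end{thm}

\begin{proof}
The words $s_{i_1}\cdots s_{i_m}t_{j_1}\cdots t_{j_n}$ span~$L_\infty$. So
every $r\in L_\infty$ can be written as a finite sum
$r=\sum_{a\in\Nz^2}T_a(z_a)$. Define a seminorm by taking the infimum over
all such expressions:
\[
\|r\|_0=\inf\Big(\sum_aw(a)^p\|z_a\|_p^p\Big)^{1/p}.
\]
This is a quotient of the norm on the finitely supported functions in a
weighted $\ell^p$~space on a countable set. Its Hausdorff completion is
therefore a quotient of~$\ell^p$. We have $\|x_\ld\|_0,\|y_\ld\|_0\leq 8$
for all $\ld\in\Lambda$. Since $y_\ld\in\sum_js_jR$ and
$x_\ld\in\sum_jRt_j$, Lemma~\ref{L:R}(\ref{L:R-2}) shows that $\Phi$
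vanishes on the range of $T_a$ for $a\neq(0,0)$. Hence
$|\Phi(r)|\leq\|r\|_0$.

Let $r=\sum_aT_a(z_a)$ and $r'=\sum_aT_a(z'_a)$. Set $f(a)=\|z_a\|_p$ and
$f'(a)=\|z'_a\|_p$, and extend these functions by zero to~$\Z^2$. By
Lemma~\ref{L:Rewrite}, the product $rr'$ has an expression whose $a$th
coefficient function has norm at most $(\theta*f*f')(a)$. We have
\[
w(h+a+a')\leq 2w(h)\big(w(a)+w(a')\big).
\]
So Young's inequality on $\Z^2$ gives
\[
\|rr'\|_0\leq\|w\cdot(\theta*f*f')\|_p
 \leq 2\|w\theta\|_1\big(\|wf\|_p\|f'\|_1+\|f\|_1\|wf'\|_p\big).
\]
Here $\|w\theta\|_1<\infty$. Also
$1/w\in\ell^2(\Z^2)\subset\ell^{p'}(\Z^2)$, and
$\|f\|_1\leq\|1/w\|_{p'}\|wf\|_p$, and likewise for~$f'$. With
$K_1=4\|w\theta\|_1\|1/w\|_{p'}$, which is at least~$1$, we conclude that
$\|rr'\|_0\leq K_1\|r\|_0\|r'\|_0$.

Thus $\|r\|=K_1\|r\|_0$ is a regular seminorm, and
\[
\|X_{\nu,\om}\|\cdot\|Y_{\nu,\om}\|\leq 64K_1^2\,2^{-2\ep k}
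\]
for $\nu=(k,l)$ with $k\geq k_0$. Let $A_p$ be the reduced completion. It
is a quotient of a quotient of~$\ell^p$. It is purely infinite and simple
by Proposition~\ref{P:PI}, and contractible by Proposition~\ref{P:Crit}.
The unital map $L_\infty\to A_p$ has dense range, and is injective because
$L_\infty$ is simple. If one wants $\|1\|=1$, one can pass to the
equivalent norm given by the left regular representation.
\end{proof}

\begin{cor}\label{C:Refl}
There is an infinite dimensional amenable Banach algebra whose underlying
Banach space is superreflexive.
\end{cor}

\begin{proof}
The algebra $A_p$ is amenable, and quotients of $\ell^p$ are uniformly
convex for $p\in(1,2)$.
\end{proof}

\section{Sharpness of the exponents}\label{Sec:Sharp}

We finish by showing that neither the condition $p<2$ nor the passage to
quotients can be avoided. The first step of the next proof is the classical
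argument behind the results of \cite{Ta} and~\cite{Se}.

We use three facts about type and cotype (see Chapters 6 and~7
of~\cite{AK}). Type~$2$ passes to quotients. The dual of a space of
type~$2$ has cotype~$2$. Finally, by Kwapie\'n's theorem, every bounded
operator from a space of type~$2$ to a space of cotype~$2$ factors through
a Hilbert space.

\begin{prp}\label{P:Obs}
Let $A$ be an infinite dimensional contractible Banach algebra.
\begin{enumerate}
\item\label{P:Obs-1}
$A$ does not have type~$2$.
\item\label{P:Obs-2}
If $A$ is simple and $E$ is a Banach space with the approximation property,
then there is no nonzero continuous homomorphism $A\to L(E)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\sum_ia_i\otimes b_i$ be a diagonal, with
$\sum_i\|a_i\|\cdot\|b_i\|<\infty$. Let $N$ be the set of $c\in A$ for
which the operator $a\mapsto ac$ on $A$ is compact. This is a closed ideal,
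and $1\notin N$. For $f\in A^*$, set $c_f=\sum_if(b_i)a_i$. The diagonal
relation gives $ac_f=\sum_if(b_ia)a_i$ for all $a\in A$, so $c_f\in N$.
Set $Q=A/N$, and use the same letters for images in~$Q$. Then
\begin{equation}\label{Eq:Ghost}
\sum_if'(a_i)f(b_i)=0\qquad\text{for all }f,f'\in Q^*.
\end{equation}

Suppose that $A$ has type~$2$. Choose $h\in Q^*$ with $h(1)=1$. By the facts
above, the operator $Q\to Q^*$ defined by the form $(a,b)\mapsto h(ab)$
factors through a Hilbert space. So there are a set $\Gamma$ and bounded
linear maps $U,W\colon Q\to\ell^2(\Gamma)$ such that
$h(ab)=\sum_{n\in\Gamma}(Ua)(n)(Wb)(n)$. Absolute convergence
and~(\ref{Eq:Ghost}) give
\[
1=\sum_ih(a_ib_i)=\sum_{n\in\Gamma}\sum_i(Ua_i)(n)(Wb_i)(n)=0.
\]
This contradiction proves~(\ref{P:Obs-1}).

For~(\ref{P:Obs-2}), simplicity gives $Q=A$. Let $\rho\colon A\to L(E)$ be
a nonzero continuous homomorphism. Choose $\xi\in E$ and $f\in E^*$ with
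$f(\rho(1)\xi)=1$. The tensor
$\sum_i\rho(a_i)^*f\otimes\rho(b_i)\xi\in E^*\pt E$ has trace~$1$.
By~(\ref{Eq:Ghost}), it induces the zero operator on~$E$. Grothendieck's
criterion (Theorem 1.e.4 of~\cite{LT}) says that no such tensor exists if
$E$ has the approximation property.
\end{proof}

In particular, the algebras of Theorems \ref{T:Emb} and~\ref{T:Lp} are
amenable and fail the approximation property. They have no nonzero
continuous representation on any $L^q$~space.

\begin{thm}\label{T:Sharp}
Let $p\in[1,\infty)$.
\begin{enumerate}
\item\label{T:Sharp-1}
There is an infinite dimensional contractible Banach algebra which is
isomorphic as a Banach space to a quotient of $\ell^p$ if and only if
$p<2$.
\item\label{T:Sharp-2}
There is a closed subspace or quotient $E$ of $\ell^p$ such that $L(E)$ has
an infinite dimensional contractible closed subalgebra if and only if
$p\neq 2$.
\end{enumerate}
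\end{thm}

\begin{proof}
For $p\in(1,2)$, existence in~(\ref{T:Sharp-1}) is Theorem~\ref{T:Lp}. It
follows for $p=1$, because every separable Banach space is a quotient
of~$\ell^1$. For $p\geq 2$, quotients of $\ell^p$ have type~$2$, so
Proposition~\ref{P:Obs}(\ref{P:Obs-1}) applies.

For~(\ref{T:Sharp-2}), if $p<2$ we let an algebra
from~(\ref{T:Sharp-1}) act on itself. If $p>2$, then $(A_{p'})^*$ is
isomorphic to a closed subspace of~$\ell^p$. The adjoints of the right
multiplication operators on $A_{p'}$ form a closed algebra of operators on
this space, isomorphic to~$A_{p'}$. If $p=2$, then $E$ is a Hilbert space,
and contractible closed algebras of operators on Hilbert space are finite
dimensional by~\cite{PS}.
\end{proof}

Our proofs use infinitely many generators, and produce only algebras
without nonzero traces. We do not know whether either feature is essential.

\begin{qst}
Does $L_d$ have a contractible completion for $2\leq d<\infty$?
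\end{qst}

\begin{qst}
Is there an infinite dimensional simple contractible Banach algebra with a
continuous normalized trace?
\end{qst}

\end{document}
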